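\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mon}{Mon}

\begin{document}
\title[Density of elliptic curves]{Density of elliptic curves in varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

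\begin{abstract}
Let $X$ be a very general polarized hyper-K\"ahler variety of $K3^{[n]}$-type, of any degree and divisibility. We prove that the elliptic curves in $X$ are Zariski dense, even if only the curves in one isogeny class are allowed. Outside a meagre subset of the moduli space they are dense in the classical topology.

The curves are first constructed in a Hilbert scheme of points. We then make their classes proportional to the polarization, by passing to an \'etale cover and deforming different parts of the cover in different birational models of the Kuranishi family.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The density problem}
By a \emph{hyper-K\"ahler manifold} we mean a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. The deformations of the Hilbert scheme $S^{[n]}$ of a K3 surface $S$ are said to be of \emph{$K3^{[n]}$-type}. We call an integral curve \emph{elliptic} if its normalization has genus one, and its isogeny class is that of the normalization.

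A projective K3 surface is covered by elliptic curves, by the theorem of Bogomolov and Mumford \cite{MoMu}, \cite[Ch.~13]{HK3}. In a hyper-K\"ahler variety of higher dimension, elliptic curves are still expected to move in one-parameter families, and such a family sweeps out only a surface. The form of the Bogomolov--Mumford theorem which is compatible with this count is the following question: \emph{is the union of all elliptic curves dense?} It sharpens Lang's prediction \cite{Lang} that, in a variety which is not of general type, the non-constant images of abelian varieties are Zariski dense.

Much more is known about rational curves, see \cite{CMP, MP2}. Nesterov and Oberdieck \cite{NO} studied the elliptic curves in the primitive class. They showed that these form a one-dimensional family on the variety of lines of a general cubic fourfold, and counted them in general under a transversality hypothesis. The variety of lines is also covered by surfaces birational to abelian surfaces \cite{AV, Xu}, but for an arbitrary polarization no such structure is known. For K3 surfaces, density in the classical topology was studied by Chen and Lewis \cite{CL}.

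\subsection{The main result}
We answer the question for the very general member of every polarized family of $K3^{[n]}$-type.

\begin{thm} \label{MainThm}
Let $n \geq 2$, and let $\CM$ be a connected component of the moduli space of polarized hyper-K\"ahler varieties of $K3^{[n]}$-type.
\begin{enumerate}
\item[a)] Let $X \in \CM$ be very general. Then for every elliptic curve $E$, the union of the elliptic curves in $X$ which are isogenous to $E$ is Zariski dense.
\item[b)] For $X$ outside a meagre subset of $\CM$, each of these unions is dense in the classical topology.
\end{enumerate}
\end{thm}

The curves we construct have unramified normalization maps. We do not prove density for every $X \in \CM$. We also do not decide whether $X$ is \emph{covered} by elliptic curves, a question considered by Voisin \cite{V}.

\subsection{Hilbert schemes of points}
Call a projective K3 surface $S$ \emph{admissible} if $\Pic(S)$ has rank $5$ and contains no class of square $-2$. The obvious elliptic curves in $S^{[n]}$, where one point moves and the others are fixed, come in families of excess dimension. Our first step is to find a dense set of curves with no excess. As in \cite{Pand, NO}, we measure this with the complex structure of the domain held fixed. We write $(\,,)$ for the Beauville--Bogomolov form, and use it to view curve classes as elements of $\Pic(X)_{\BQ}$.

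\begin{prop} \label{PropHilb}
Let $S$ be admissible, let $X = S^{[n]}$, and let $e \in \Pic(S) \subset \Pic(X)$ be the fiber class of a genus one fibration on $S$. Let $O \subset X$ be a non-empty open set and let $\CC \subset \Pic(X)_{\BR}$ be an open cone containing $e$. Then there is an immersion $f : E \to X$ of a smooth elliptic curve such that:
\begin{enumerate}
\item[a)] $f(E)$ meets $O$, and $f_*[E] \in \CC$.
\item[b)] For every $N \geq 1$ there is a connected \'etale cover $\rho : \tilde E \to E$ of degree $N$ with $h^0(\tilde E, \rho^* f^* T_X) = 1$.
\end{enumerate}
\end{prop}

\subsection{Changing the curve class}
A curve can only follow those deformations of $X$ along which its class stays algebraic. The classes in Proposition~\ref{PropHilb} are close to an isotropic ray, so they are far from any given polarization. The second step removes this obstacle.

\begin{prop} \label{PropDef}
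Let $S$ be admissible, and let $\CX \to B$ be the Kuranishi family of $X = S^{[n]}$. Let $h \in \Pic(X)$ satisfy $(h,h) > 0$, and let $B_h \subset B$ be the hypersurface where $h$ is of type $(1,1)$. For every open set $\CV \subset \CX$ which meets $X$ there is a neighborhood $B'$ of $0$ in $B_h$ with the following property. If $b \in B'$ and $X_b$ has Picard rank one, then every isogeny class is represented by an elliptic curve in $X_b$ which meets $\CV$.
\end{prop}

The family $\CX$ has many birational models with the same central fiber, indexed by a group $W$ of monodromy operators. An elliptic curve of class $\beta$ meets the locus where two models differ in finitely many points. We take an \'etale cover of the curve and choose a model separately near each preimage of such a point. The cover then deforms as if its class were a weighted sum of the classes $w\beta$, with weights that we can prescribe. This is where genus one is used: \'etale covers of every degree exist, and they have the same expected dimension.

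\subsection{Plan of the paper}
Proposition~\ref{PropHilb} is proved in Section~\ref{SecHilb} and Proposition~\ref{PropDef} in Section~\ref{SecDef}. Section~\ref{SecModuli} shows that birational models of admissible Hilbert schemes are dense in $\CM$, and deduces the theorem.

\subsection{Conventions}
We work over $\BC$. Open and dense refer to the classical topology unless we say Zariski. A very general point is one outside countably many proper closed algebraic (or, in a Kuranishi space, analytic) subsets. The exceptional divisor of $S^{[n]}$ has class $2\delta$, so that $H^2(S^{[n]},\BZ) = H^2(S,\BZ) \oplus \BZ\delta$ and $(\delta,\delta) = 2-2n$.

\section{Hilbert schemes of points} \label{SecHilb}

\subsection{Overview}
The map $f$ will be given by $n$ maps $\varphi_1, \ldots, \varphi_n : E \to S$. The first has very large degree and collides exactly once with each of the others. The collisions prevent the $\varphi_i$ from being translated independently. As the degree of $\varphi_1$ grows, the linearized deformation problem splits into $n-1$ copies of a single scalar condition, which we study in Lemma~\ref{LemGreen}.

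\subsection{Admissible surfaces}
Let $S$ be admissible. We use the standard facts in \cite[Ch.~2, 7, 8, 11]{HK3}. There are no $(-2)$-curves, so the ample cone is the positive cone. Each rational isotropic ray on its boundary defines a genus one fibration with integral fibers. By Meyer's theorem there are infinitely many such rays.

None of these fibrations is isotrivial. Otherwise all singular fibers would be cuspidal and $j$ would vanish identically. The Jacobian fibration would then have a non-symplectic automorphism of order three. This is impossible, since it is a K3 surface of the same Picard rank as $S$, and so its transcendental lattice has odd rank.

We call a smooth fiber $G$ \emph{non-split} if the extension
\[ 0 \to T_G \to T_S|_G \to \CO_G \to 0 \]
does not split. Its class is the Kodaira--Spencer class, so all but finitely many fibers are non-split. The fibers in any given isogeny class lie over a dense subset of the base.

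Let $\pi : S \to \BP^1$ be the fibration with fiber class $e$. The stabilizer of $e$ in $O(\Pic(S))$ contains unipotent elements of infinite order. By the Torelli theorem a power of such an element is induced by an automorphism $\tau$ of $S$. The action of $\tau$ on $\BP^1$ preserves the $j$-function, so it has finite order. Passing to a further power, we assume that $\pi \circ \tau = \pi$ and that $\tau$ acts on the smooth fibers by translations.

Choose a second genus one fibration $\pi'$ and a non-split fiber $F$ of $\pi'$ which avoids the finitely many critical points of $\pi$. The next lemma is well known, compare \cite{BT, Can}.

\begin{lemma} \label{LemDense}
The union of the curves $\tau^k(F)$, $k \in \BZ$, is dense in $S$.
\end{lemma}
\begin{proof}
The curve $F$ meets every fiber of $\pi$. Hence it suffices to show that $\tau$ has dense orbits on the fibers over a dense subset of $\BP^1$. Over a small disc write the fibers as $\BC/(\BZ + \BZ\omega)$ and the translation as $x + y\omega$, with $x,y$ real analytic. The orbits in a fiber are dense unless $1,x,y$ are linearly dependent over $\BQ$.

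Suppose that this happens at all points of the disc. By Baire's theorem one relation holds identically. After a change of basis of the lattice, $y$ is then constant. So $x$ is real and holomorphic, hence constant as well. By analytic continuation the point $(x,y) \in \BR^2/\BZ^2$ is fixed by the monodromy group. This group has finite index in $\mathrm{SL}_2(\BZ)$, because $j$ is not constant. Thus $(x,y)$ is torsion and $\tau$ has finite order, a contradiction.
\end{proof}

\subsection{A finiteness lemma}
Choose an origin on $F$ and let $t$ be a linear coordinate on its universal cover. We give each $\eta \in \Pic^0(F)$ its flat unitary structure, and take Laurent expansions with respect to $t$ and flat unitary trivializations.

If $\eta$ is non-trivial, then $T_S|_F \otimes \eta$ has no cohomology. Hence for $p \in F$ and $v \in T_pS$ it has a unique meromorphic section $s_{p,v}$ which is regular away from $p$ and has at most a simple pole at $p$, with residue $v$. If $v$ spans the line $\ker d\pi_p$, then $d\pi(s_{p,v})$ is regular at $p$. We say that $p$ is \emph{$\eta$-special} if $d\pi(s_{p,v})$ vanishes at $p$ for such $v$.

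\begin{lemma} \label{LemGreen}
For non-trivial $\eta$ there are only finitely many $\eta$-special points.
\end{lemma}
\begin{proof}
In a local holomorphic frame we have
\[ s_{p,v}(t) = \frac{v}{t-p} + R(t,p)v, \]
where $R$ is holomorphic in $(t,p)$ by cohomology and base change. So the special points form an analytic subset of $F$, and we must show that it is not all of $F$.

Work near a ramification point $p_0$ of $\pi|_F$, and use a local coordinate on $\BP^1$. Since $\pi$ is a submersion at $p_0$, there is a frame $e_1,e_2$ of $T_S|_F$ with $e_1$ tangent to $F$ and $d\pi(e_2) = 1$. The function $\alpha = d\pi(e_1)$ vanishes at $p_0$, but not identically. The subbundle $T_F \otimes \eta$ also has no cohomology, so $R(t,p)e_1$ is a multiple of $e_1$. For $v = e_1 - \alpha(p)e_2$ the value of $d\pi(s_{p,v})$ at $p$ is therefore
\[ \alpha'(p) + \alpha(p)u(p) \]
with $u$ holomorphic. This is not identically zero, because $\alpha'/\alpha$ has a pole at $p_0$.
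\end{proof}

\subsection{Construction of the curve}
Choose disjoint non-empty open sets $O_1, \ldots, O_n \subset S$ such that $O$ contains every subscheme consisting of one point from each $O_i$. We fix the following data.

First, choose $p \in F$ which is not $\eta$-special for any $\eta$ of order between $2$ and $2n$. We require that the fiber $G$ of $\pi$ through $p$ is non-split, is isogenous to $F$, is transverse to $F$, and meets $O_1$.

Second, by Lemma~\ref{LemDense} choose $k_j \in \BZ$ and $q_j \in F$ for $2 \leq j \leq n$, such that the curves $F_j = \tau^{k_j}(F)$ are distinct and $\tau^{k_j}(q_j) \in O_j$. After moving the $q_j$ slightly we may assume that they are distinct, and that
\begin{equation} \label{nocoll}
\tau^{k_i}(q_i + t) \neq \tau^{k_j}(q_j + t) \quad \text{for all } t \in F \text{ and } i \neq j.
\end{equation}
Indeed, this excludes finitely many values of $q_i - q_j$. Put $p_j = \tau^{k_j}(p) \in G \cap F_j$.

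Third, let $E = F$ and choose an \'etale map $\psi : E \to G$.

For a large integer $m$ define $\varphi_1(t) = \psi(mt)$. The fibers of $\varphi_1$ become dense in $E$ as $m \to \infty$. So we can choose points $t_j = t_j(m)$ with
\[ \varphi_1(t_j) = p_j, \qquad t_j \to p - q_j \qquad (2 \leq j \leq n), \]
and a point $t_1 = t_1(m)$ with $\varphi_1(t_1) \in O_1$ and $t_1 \to 0$. Define
\[ \varphi_j(t) = \tau^{k_j}(p + t - t_j) \qquad (2 \leq j \leq n). \]
For large $m$ the points $t_2, \ldots, t_n$ are distinct, and $\varphi_i(t_1) \in O_i$ for all $i$.

\begin{lemma} \label{LemColl}
For $m$ sufficiently large and divisible, the only coincidences among the points $\varphi_1(t), \ldots, \varphi_n(t)$ are $\varphi_1(t_j) = \varphi_j(t_j)$ for $2 \leq j \leq n$.
\end{lemma}
\begin{proof}
By \eqref{nocoll} and compactness the points $\varphi_2(t), \ldots, \varphi_n(t)$ are always distinct. Suppose that $\varphi_1(t) = \varphi_j(t)$ with $t \neq t_j$. Then $p' = p + t - t_j$ is one of the finitely many points of $F \cap G$ other than $p$. Let $u$ be the difference $p' - p$ taken in $F$, and let $d \neq 0$ be the same difference taken in $\Pic^0(G)$. Since $\tau$ is a translation on $G$, the coincidence says that $m\,\psi_*(u) = d$. If $u$ is torsion, this fails for sufficiently divisible $m$. Otherwise it holds for at most one $m$.
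\end{proof}

From now on $m$ is as in the lemma. Let $f : E \to X$ be the morphism which extends $t \mapsto \{\varphi_1(t), \ldots, \varphi_n(t)\}$. Its image meets $O$.

We describe $f$ near $t_j$, and center the coordinate $t$ there. Choose coordinates $(x,y)$ on $S$ at $p_j$ as follows. The function $y$ is the pullback by $\pi$ of a local coordinate, and vanishes on $G$. The function $x$ is the pullback by $\pi' \circ \tau^{-k_j}$ of a local coordinate, and vanishes on $F_j$. We choose $x$ so that $x \circ \psi$ is the centered linear coordinate on $E$. These choices do not depend on $m$, and
\[ \varphi_1(t) = (mt, 0), \qquad \varphi_j(t) = (0, g(t)), \]
where $g$ has a simple zero and is independent of $m$. The functions
\begin{equation} \label{coords}
x_1 + x_j, \qquad y_1 + y_j, \qquad (x_1 - x_j)^2, \qquad \frac{y_1 - y_j}{x_1 - x_j},
\end{equation}
together with coordinates of the other $n-2$ points, are coordinates on $X$ at $f(t_j)$. Along $f$ they take the values
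\[ mt, \qquad g(t), \qquad m^2t^2, \qquad \lambda(t) := -\frac{g(t)}{mt}. \]
Hence $f$ is an immersion. It meets the exceptional divisor at $n-1$ points with multiplicity two, so
\begin{equation} \label{class}
f_*[E] = m^2 \deg(\psi)\, e + \sum_{j=2}^n [F_j] - \frac{\delta}{2}.
\end{equation}

\subsection{Infinitesimal deformations}
A section of $f^*T_X \otimes \eta$ is a tuple $(s_1, \ldots, s_n)$ of meromorphic sections of the bundles $\varphi_i^*T_S \otimes \eta$. For $j \geq 2$ the section $s_j$ is regular away from $t_j$, and $s_1$ is regular away from $t_2, \ldots, t_n$. Near $t_j$ put $a_i = dx(s_i)$ and $c_i = dy(s_i)$ for $i = 1, j$. Differentiating \eqref{coords} shows that the remaining condition is the regularity of
\[ a_1 + a_j, \qquad c_1 + c_j, \qquad t(a_1 - a_j), \qquad \frac{c_1 - c_j - \lambda (a_1 - a_j)}{t}. \]
So all poles are simple. If $r_j = \Res_{t_j} a_j$ and $[\,\cdot\,]_k$ denotes the coefficient of $t^k$, then
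\begin{gather}
\Res_{t_j} s_j = -\Res_{t_j} s_1 = r_j \big( \partial_x + \lambda(0)\partial_y \big), \label{res} \\
[c_j]_0 = [c_1]_0 - [\lambda(a_1 - a_j)]_0. \label{const}
\end{gather}

\begin{lemma} \label{LemTriv}
We have $h^0(E, f^*T_X) = 1$.
\end{lemma}
\begin{proof}
The function $x$ is defined along all of $F_j$. So $a_j$ is a meromorphic function on $E$ with at most one simple pole, and $r_j = 0$. By \eqref{res} all $s_i$ are regular. The bundles $\varphi_i^*T_S$ are non-split extensions of $\CO_E$ by $\CO_E$, hence $s_i = \gamma_i \varphi_i'$ with $\gamma_i \in \BC$. Now \eqref{const} reads $\gamma_j g'(0) = \gamma_1 g'(0)$. Thus the section is a multiple of $f'$.
\end{proof}

\begin{lemma} \label{LemTors}
Let $\eta$ have order between $2$ and $2n$. Then $H^0(E, f^*T_X \otimes \eta) = 0$ for large $m$.
\end{lemma}
\begin{proof}
Suppose that a non-zero section exists for infinitely many $m$. The bundles $\varphi_i^*T_S \otimes \eta$ have no sections, so the $r_j$ do not all vanish. Normalize by $\max_j |r_j| = 1$, and pass to a subsequence along which $r_j \to r_j^{\infty}$. We take the limit in \eqref{const}. Note that $\lambda(0)$ and $\lambda'(0)$ are $O(1/m)$.

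Up to a translation of $E$ and the automorphism $\tau^{k_j}$, the section $s_j$ is $s_{p,v}$ with $v$ given by \eqref{res}. Hence $[a_j]_{-1}$ and $[a_j]_0$ are bounded. The vector $\partial_x$ spans $\ker d\pi$, we have $\pi \circ \tau = \pi$, and $p$ is not $\eta$-special. Therefore
\begin{equation} \label{limit}
\big| [c_j]_0 \big| \to C_j\, |r_j^{\infty}| \quad \text{with } C_j > 0.
\end{equation}

Next we bound $s_1$. Write $z$ for the linear coordinate on the source of $\psi$, and let $\epsilon = \psi'(z)$. By Hodge theory on $E$ there is a $C^{\infty}$ section $\nu$ of $\psi^*T_S$ with
\[ dy(\nu) = 1, \qquad \bar\partial \nu = \kappa\, \epsilon\, d\bar z, \qquad \kappa \in \BC. \]
Write $s_1(t) = P(t)\epsilon(mt) + Q(t)\nu(mt)$, so that $Q = c_1$ near $t_j$. Away from the poles, $s_1$ is holomorphic precisely when $\bar\partial Q = 0$ and $\bar\partial P + m\kappa Q\, d\bar t = 0$. Hence
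\[ s'(t) = P(t)\epsilon(t) + mQ(t)\nu(t) \]
is a meromorphic section of $\psi^*T_S \otimes \eta$. This bundle has no cohomology and does not depend on $m$. The poles of $s'$ are simple and lie at the points $t_j$, which have distinct limits. Its residues are bounded, by \eqref{res} and because $m\lambda(0)$ is constant. It follows that each Laurent coefficient at $t_j$ of the meromorphic germs
\[ mQ \qquad \text{and} \qquad P_j = P + \kappa \bar t\, mQ \]
is bounded independently of $m$.

Center $z$ at $mt_j$. The section $\nu_0 = \nu - \kappa \bar z \epsilon$ is holomorphic near $z = 0$, and $s_1 = P_j\, \epsilon(mt) + Q\, \nu_0(mt)$. Since $dx(\epsilon) = 1$, we obtain
\[ a_1(t) = P_j(t) + Q(t)\,u(mt), \qquad u = dx(\nu_0). \]
There are finitely many possibilities for the germ $u$, because $mt_j \in \psi^{-1}(p_j)$. Thus $[a_1]_{-1}$ and
\[ [a_1]_0 = [P_j]_0 + [Q]_0\, u(0) + m[Q]_{-1}\, u'(0) \]
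are bounded, while $[c_1]_0 = [Q]_0 = O(1/m)$.

So the right side of \eqref{const} tends to zero. By \eqref{limit} all $r_j^{\infty}$ vanish, which contradicts the normalization.
\end{proof}

\subsection{Proof of Proposition~\ref{PropHilb}}
Take $m$ sufficiently large and divisible. Part a) follows from the construction and \eqref{class}.

The bundle $V = f^*T_X$ has degree zero. It is semistable, since a subbundle of positive degree would contradict Lemma~\ref{LemTors}. If $H^0(V \otimes \eta) \neq 0$, then $\eta^{-1}$ is a Jordan--H\"older factor of $V$. Hence there are fewer than $2n$ non-trivial $\eta$ with this property. By Lemma~\ref{LemTors}, those of finite order have order greater than $2n$.

Fix $N$ and a point $\eta$ of order $r$ dividing $N$. The group $\mathrm{GL}_2(\BZ/N)$ acts transitively on the cyclic subgroups of order $r$ in $\Pic^0(E)$, and there are at least $r$ of these. So the proportion of cyclic subgroups of order $N$ which contain $\eta$ is at most $1/r$. Consequently there is a cyclic subgroup $K$ of order $N$ with $H^0(V \otimes \eta) = 0$ for all non-trivial $\eta \in K$. The associated cover $\rho$ satisfies
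\[ h^0(\rho^*V) = \sum_{\eta \in K} h^0(V \otimes \eta) = 1 \]
by Lemma~\ref{LemTriv}. \qed

\section{Changing the curve class} \label{SecDef}

\subsection{Inseparable families}
Let $\Lambda$ be the $K3^{[n]}$ lattice, and let $\mathfrak{M}$ be a connected component of the moduli space of marked manifolds of $K3^{[n]}$-type. Its stabilizer $\Mon \subset O(\Lambda)$ is the monodromy group, and has finite index. We use the global Torelli theorem in the following form \cite{Ver}, \cite[Thm.~2.2]{M1}: two points of $\mathfrak{M}$ with the same period are bimeromorphic manifolds, and they coincide if the Picard group is trivial. We also use that in $K3^{[n]}$-type automorphisms act faithfully on $H^2$, see \cite[Prop.~10]{Be} and \cite[Thm.~2.1]{HT}.

The next lemma is a version for families of \cite[Thm.~4.3]{H}, and the first half of its proof follows Huybrechts' argument.

\begin{lemma} \label{LemFam}
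Let $X, X' \in \mathfrak{M}$ have the same period. Identify the bases of their Kuranishi families $\CX \to B$ and $\CX' \to B$ by the period map. After shrinking $B$ there is a unique bimeromorphic map $\Phi : \CX \dashrightarrow \CX'$ over $B$ which is an isomorphism of marked manifolds on the very general fiber. It is an open embedding near a dense Zariski open subset of $X$.
\end{lemma}
\begin{proof}
For very general $b$ there is a unique marked isomorphism $X_b \to X'_b$. The relative cycle space of $\CX \times_B \CX'$ has countably many irreducible components. They are proper over $B$ by Bishop's theorem, since the fibers carry a continuous family of K\"ahler forms. So one component contains graphs of marked isomorphisms and surjects onto $B$. By the uniqueness of these isomorphisms it is bimeromorphic to $B$. The closure $\CG \subset \CX \times_B \CX'$ of the union of its graphs defines $\Phi$.

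Let $Z_0 \subset X \times X'$ be a cycle of this component over $0$. Let $\sigma, \sigma'$ be symplectic forms whose classes correspond under the markings. By continuity
\[ \int_{Z_0} \sigma^n \wedge \overline{\sigma'}^{\,n} = \int_X \sigma^n \wedge \bar\sigma^n \neq 0. \]
Hence some component $Z \subset \CG$ of $Z_0$ dominates both factors. Neither factor is uniruled, so there is a point $(x,x') \in Z$ such that no rational curve passes through $x$ or $x'$. The fibers of a proper modification of a manifold are rationally chain connected, by Hironaka's theorem. Thus the fibers of $\CG \to \CX$ and $\CG \to \CX'$ through $(x,x')$ are points. By Zariski's main theorem both projections are isomorphisms near $(x,x')$. The locus where this fails is analytic, which gives the last claim.
\end{proof}

For $b$ near $0$ the map $\Phi$ therefore restricts to a bimeromorphic map $\Phi_b : X_b \dashrightarrow X'_b$. If $X_b$ is projective of Picard rank one, then $\Phi_b$ is an isomorphism, since it is an isomorphism in codimension one and identifies the ample generators.

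\subsection{The group $W$}
Let $X = S^{[n]}$ with $S$ admissible. Let $\Gamma$ be the group of monodromy operators of $X$ which preserve the Hodge structure. It acts on the germ $(B,0)$ through the period map. For $w \in \Gamma$, apply Lemma~\ref{LemFam} to two markings of $X$ which differ by $w$. We obtain a bimeromorphic self-map $\Phi_w$ of the germ of $\CX$ along $X$, covering the action of $w$ on $B$. By uniqueness, $w \mapsto \Phi_w|_X$ is a homomorphism from $\Gamma$ to the group of birational self-maps of $X$. Let $W$ be its kernel.

\begin{lemma} \label{LemW}
Let $e$ be as in Proposition~\ref{PropHilb}, and let $h$ lie in the positive cone of $\Pic(X)_{\BR}$. There are $w_1, \ldots, w_6 \in W$ such that $w_1e, \ldots, w_6e$ is a basis of $\Pic(X)_{\BR}$ in which all coordinates of $h$ are positive.
\end{lemma}
\begin{proof}
We first check that $W$ contains the reflection $R$ in $\delta$. Let $X \to Y$ be the Hilbert--Chow morphism. By \cite[Thm.~2.2]{Na} and \cite[Thm.~1.4]{M2} it extends to a morphism of Kuranishi families, and the induced map $B \to \mathrm{Def}(Y)$ is the quotient by $R \in \Gamma$. So $\CX$ and $R^*\CX$ both map to the pullback of the Kuranishi family of $Y$. These maps are isomorphisms near the complement of the exceptional divisor in $X$, and on very general fibers. A very general fiber has no automorphisms other than the identity, so the resulting map $\CX \dashrightarrow R^*\CX$ is $\Phi_R$. It restricts to the identity on $X$.

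The image of $\Gamma$ in $O(\Pic(X))$ has finite index. Hence it is a lattice in the isometry group of the hyperbolic $5$-space attached to $\Pic(X)_{\BR}$. The image of $W$ is a non-trivial normal subgroup. It is infinite, since otherwise its fixed locus would be a non-empty proper geodesic subspace invariant under the lattice. Its limit set is then non-empty and invariant under the lattice, so it is the whole sphere at infinity. A non-elementary discrete group acts minimally on its limit set \cite[Ch.~12]{Rat}. Thus the rays spanned by the classes $we$ are dense in the boundary of the positive cone.

Choose a basis of isotropic vectors in this boundary in which $h$ has positive coordinates, and approximate its rays by such rays.
\end{proof}

\subsection{Proof of Proposition~\ref{PropDef}}
After changing its sign we may assume that $h$ is in the positive cone. Choose $w_1, \ldots, w_6$ as in Lemma~\ref{LemW}. Let $\CX_i \to B$ be the pullback of $\CX$ by $w_i^{-1}$. Its central fiber is $X$, and $\Phi_{w_i^{-1}}$ gives a bimeromorphic map
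\[ \Phi_i : \CX \dashrightarrow \CX_i \]
over $B$. There is an open set $\CU \subset \CX$ on which all $\Phi_i$ are open embeddings, such that $U = \CU \cap X$ is a dense Zariski open subset of $X$. By the definition of $W$, each $\Phi_i$ is the identity on $U$.

\medskip
\noindent\emph{Step 1. The curve.}
Let $\CC$ be the set of all $\beta \in \Pic(X)_{\BR}$ such that $w_1\beta, \ldots, w_6\beta$ is a basis in which $h$ has positive coordinates. It is an open cone containing $e$. Apply Proposition~\ref{PropHilb} to $\CC$ and $O = \CV \cap U$. We get $f : E \to X$, of class $\beta$, and positive integers $k_i$ with
\begin{equation} \label{sum}
\sum_{i=1}^6 k_i\, w_i\beta = c\,h, \qquad c > 0.
\end{equation}
Let $\rho : \tilde E \to E$ be the cover in Proposition~\ref{PropHilb} b) for $N = \sum_i k_i$, and put $\tilde f = f \circ \rho$.

The set $\Sigma = f^{-1}(X \setminus U)$ is finite. Choose small disjoint discs around its points, whose closures miss some point of $f^{-1}(O)$. They lift to discs $D_s$ around the points $s \in \rho^{-1}(\Sigma)$. Assign to each $s$ an index $i(s) \in \{1, \ldots, 6\}$, in such a way that over every point of $\Sigma$ the index $i$ occurs exactly $k_i$ times.

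\medskip
\noindent\emph{Step 2. Gluing.}
Let $\CE \to \Delta$ be a deformation of $\tilde E$ over a small disc, with non-constant $j$-invariant. Extend the discs to product neighborhoods $D_s \times \Delta \subset \CE$. Let $D'_s \subset D_s$ be smaller closed discs around $s$, and let $\CE^{\circ}$ be the complement of the sets $D'_s \times \Delta$. Glue
\[ \CE^{\circ} \times \CU \qquad \text{and} \qquad (D_s \times \Delta) \times \CX_{i(s)}, \quad s \in \rho^{-1}(\Sigma), \]
by the open embeddings $\mathrm{id} \times \Phi_{i(s)}$ of $\big( (D_s \setminus D'_s) \times \Delta \big) \times \CU$. The result $\CN$ maps to $\CE$, and any two points with the same image lie in a common chart. Hence $\CN$ is Hausdorff. It is a complex manifold with a submersion to $\Delta \times B$.

The central fiber $\CN_{0,0}$ is an open subset of $\tilde E \times X$ which contains the graph of $\tilde f$. Let $H$ be the germ, at this graph, of the relative Douady space of $\CN \to \Delta \times B$. Its points over $(u,b)$ are sections of $\CN_{u,b} \to \CE_u$. The normal bundle of the graph is $\tilde f^*T_X$, and $h^0 = h^1 = 1$ for this bundle. So $H$ is defined by one equation in a neighborhood of the origin of $\Delta \times B \times H^0(\tilde f^*T_X)$. In particular,
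\begin{equation} \label{dims}
\dim H \geq \dim B + 1, \qquad \dim H_{0,0} \leq 1.
\end{equation}

\medskip
\noindent\emph{Step 3. The period.}
We claim that the image of $H$ lies in $\Delta \times B_h$. Let $\sigma_b$ be a holomorphic family of symplectic forms on the fibers of $\CX$. Let $\sigma_{i,b}$ be the symplectic form on $(\CX_i)_b = X_{w_i^{-1}b}$ with class $w_i^{-1}[\sigma_b]$. Then $\Phi_i^*\sigma_{i,b} = \sigma_b$ for very general $b$, and so on all fibers of $\CU$. These forms therefore glue to a closed holomorphic $2$-form on each $\CN_{u,b}$.

Extend $f$ to a smooth family of $C^{\infty}$ maps $f_b : E \to X_b$. Since $\Phi_i$ is the identity on $U$, we can also extend $f$ to smooth families $f_{i,b} : E \to (\CX_i)_b$ which equal $\Phi_i \circ f_b$ outside small neighborhoods of the points of $\Sigma$. Trivialize $\CE$ differentiably, compatibly with the product neighborhoods. Then $f_b \circ \rho$ on $\CE^{\circ}_u$ and $f_{i(s),b} \circ \rho$ on $D_s$ define a $C^{\infty}$ section of $\CN_{u,b} \to \CE_u$. By the choice of the indices and by \eqref{sum}, the integral of the $2$-form over this section is
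\[ \sum_i k_i \int_E f_{i,b}^*\, \sigma_{i,b} = \sum_i k_i \big( \beta, w_i^{-1}[\sigma_b] \big) = c\,\big( h, [\sigma_b] \big). \]
A section parametrized by $H$ is close to this one, hence homotopic to it. But a holomorphic $2$-form vanishes on a holomorphic curve. So $(h,[\sigma_b]) = 0$, which proves the claim.

\medskip
\noindent\emph{Step 4. Conclusion.}
We finish with the dimension argument of Ran \cite{Ran}. The germ $\Delta \times B_h$ is smooth of dimension $\dim B$. By \eqref{dims} a suitable hypersurface section of $H$ is finite over it and has at least the same dimension. Hence it is surjective. So for all $(u,b) \in \Delta \times B_h$ near the origin there is a holomorphic section of $\CN_{u,b} \to \CE_u$, and it converges to the graph of $\tilde f$ as $(u,b) \to 0$.

Suppose that $X_b$ has Picard rank one. It is projective because $(h,h) > 0$ \cite{H}, so all $\Phi_i$ restrict to isomorphisms on $X_b$. The section is then a morphism $\CE_u \to X_b$. For $(u,b)$ in a small enough neighborhood $\Delta' \times B'$ of the origin, this morphism is an immersion and its image meets $\CV$. The induced map from $\CE_u$ to the normalization of the image is unramified. Hence the image is an elliptic curve isogenous to $\CE_u$. Finally, every isogeny class occurs among the curves $\CE_u$ with $u \in \Delta'$. \qed

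\section{Polarized families} \label{SecModuli}

\subsection{Density of admissible Hilbert schemes}
Hilbert schemes are known to be dense in the marked and in the polarized moduli spaces \cite{MM, MP1}. We need the surface to be admissible, and give a direct argument. We regard periods as oriented positive planes in $\Lambda_{\BR}$.

\begin{lemma} \label{LemAdm}
Let $h \in \Lambda$ with $(h,h) > 0$. There is a dense set of periods in $h^{\perp}$ each of which is the period of a marked $S^{[n]} \in \mathfrak{M}$ with $S$ admissible.
\end{lemma}
\begin{proof}
The component $\mathfrak{M}$ contains the Hilbert schemes of a connected component of marked K3 surfaces. Let $\delta_0 \in \Lambda$ be their common half exceptional class. By the surjectivity of the period map for K3 surfaces, if $\delta \in \Mon \cdot \delta_0$, then every period in the K3 lattice $\delta^{\perp}$ is realized by a marked Hilbert scheme in $\mathfrak{M}$. Rational planes are dense, so it suffices to approximate a rational positive plane $P \subset h^{\perp}$.

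By Meyer's theorem there is a non-zero isotropic $v \in \Lambda \cap P^{\perp}$. The orbit $\Mon \cdot \delta_0$ spans $\Lambda_{\BQ}$, so it contains an element $\delta$ with $(\delta,v) \neq 0$. Choose $a \in \Lambda \cap v^{\perp}$ with $(a,a) \neq 0$. For sufficiently divisible $k$, the $k$-th power of the Eichler transvection attached to $v$ and $a$ lies in $\Mon$. It sends $\delta$ to
\[ \delta_k = \delta + k(\delta,v)a - k(\delta,a)v - \tfrac{1}{2}k^2(a,a)(\delta,v)v. \]
The lines $\BR\delta_k$ converge to $\BR v$. Hence $P$ is a limit of positive planes orthogonal to $h$ and $\delta_k$. Replacing $P$ by a nearby rational plane, we may assume that $P \subset \delta^{\perp}$.

Let $L \in \delta^{\perp}$ be a primitive vector proportional to the projection of $h$. Then $(L,L) > 0$. Choose a prime $\ell$ not dividing $2(L,L)$ such that $-2(L,L)$ is not a square modulo $\ell$. The lattice $M = \langle L, \delta \rangle^{\perp}$ has rank $21$ and is non-degenerate modulo $\ell$. So there are $b_1, \ldots, b_4 \in M$ whose reductions are a basis of a totally isotropic subspace. Choose linearly independent $a_1, \ldots, a_4 \in M \cap P^{\perp}$, and let $N_k$ be the saturation of
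\[ \langle L,\ \ell^k a_1 + b_1,\ \ldots,\ \ell^k a_4 + b_4 \rangle. \]
These generators are independent modulo $\ell$, so they give a basis of $N_k/\ell N_k$. Hence the square of any element of $N_k$ is congruent to $(L,L)$ times a square, and cannot be $-2$. As $k \to \infty$ the real span of $N_k$ converges to that of $L, a_1, \ldots, a_4$. So for large $k$ the lattice $N_k$ has signature $(1,4)$, and there are positive planes in $\delta^{\perp} \cap N_k^{\perp}$ close to $P$. A very general such plane is orthogonal to $h$, and is the period of a K3 surface with Picard lattice $N_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{MainThm}}
By adding a level structure we obtain a smooth connected variety $T$, finite and surjective over $\CM$, with a polarized family $q : \CY \to T$. Locally it is the restriction of the Kuranishi family to the Hodge locus of the polarization $h$.

Let $O \subset \CY$ be open. Call an open set $T' \subset T$ \emph{good for $O$} if, for every $t \in T'$ such that $Y_t$ has Picard rank one, every isogeny class is represented by an elliptic curve in $Y_t$ which meets $O$.

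We claim that if $O$ is non-empty, then $q(O)$ contains a non-empty good open set. By Lemma~\ref{LemAdm} there is a point $t_0 \in q(O)$ such that $Y_{t_0}$ has the same period in $\mathfrak{M}$ as some $X = S^{[n]}$ with $S$ admissible. Let $\Phi$ be the map of Lemma~\ref{LemFam} from the Kuranishi family $\CX$ of $X$ to that of $Y_{t_0}$. Identify $B_h$ with a neighborhood of $t_0$ in $T$. Since $\Phi_0$ is bimeromorphic, there is an open set $\CV \subset \CX$ meeting $X$, on which $\Phi$ is an open embedding, and whose part over $B_h$ is mapped into $O$. On the fibers of Picard rank one $\Phi$ is an isomorphism. So the neighborhood $B'$ in Proposition~\ref{PropDef} is good for $O$, as claimed.

We now apply Baire's theorem, as in \cite{CL}. Let $O_1, O_2, \ldots$ be a countable basis of the topology of $\CY$. Let $T_k$ be the union of $T \setminus \overline{q(O_k)}$ and all open sets which are good for $O_k$. It is open. It is also dense, by the claim applied to the sets $O_k \cap q^{-1}(T')$ for $T' \subset T$ open. The set $T_{\infty}$ of points of $\bigcap_k T_k$ with Picard rank one therefore has meagre complement. If $t \in T_{\infty}$ and $O_k$ meets $Y_t$, then $t$ lies in a set which is good for $O_k$. Hence the elliptic curves of each isogeny class are dense in $Y_t$. The finite map $T \to \CM$ sends meagre sets to meagre sets, and part b) follows.

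For part a), let $k \subset \BC$ be a countable algebraically closed field over which $\CY \to T$ is defined. The complex points of $T$ over the generic point of $T_k$, where $T_k$ now denotes the model of $T$ over $k$, form the complement of countably many proper closed subvarieties. In particular one of them lies in $T_{\infty}$, and its fiber satisfies the conclusion of a). The group $\mathrm{Aut}(\BC/k)$ permutes these points transitively. The conclusion of a), which concerns all isogeny classes at once, is invariant under conjugation by automorphisms of $\BC$. So it holds for all of these points. \qed

\end{document}
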